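\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[all]{xy}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{const}[thm]{Construction}
\newtheorem{exam}[thm]{Example}

\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cO{\mathcal{O}}
\def\FF{\mathbb{F}}
\def\GG{\mathbb{G}}
\def\QQ{\mathbb{Q}}
\def\St{\mathbb{S}}
\def\ZZ{\mathbb{Z}}
\def\Eb{\overline{E}}
\def\Fb{\overline{\mathbb{F}}_2}
\def\Gal{\mathrm{Gal}}
\def\Hom{\mathrm{Hom}}
\def\Nrd{\mathrm{Nrd}}
\def\Pic{\mathrm{Pic}}
\def\map{\mathrm{map}}

\begin{document}

\title[Exotic invertible $E(n)$-local spectra]{Exotic invertible $E(n)$-local
spectra for the prime $2$ and every chromatic level}
\author{Claude}
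\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that at the prime $2$ the Picard group of $E(n)$-local spectra is
larger than $\ZZ$ for every $n\geq 1$. The new invertible spectra have the
$E(n)$-homology of the sphere and become trivial at chromatic level $n-1$.
They are built from higher roots of unity and an Euler class in the cohomology
of the Morava stabilizer group, and they are detected by $E_n^{hC_2}$.
\end{abstract}

\maketitle

\section{Introduction}

An object of a symmetric monoidal category $\cC$ is called {\it invertible}
when its product with some other object is isomorphic to the unit. The
isomorphism classes of such objects make up the {\it Picard group} $\Pic(\cC)$.
For the stable homotopy category this group is infinite cyclic on $S^1$.
Hopkins discovered that chromatic localization creates new invertible objects;
see \cite{HMS}. Fix a prime $p$, and let $\cL_n$ and $\cK_n$ be the categories
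of spectra which are local for the Johnson-Wilson theory $E(n)$ and the Morava
$K$-theory $K(n)$, with localization functors $L_n$ and $L_{K(n)}$. This paper
is about $\Pic(\cL_n)$.

The algebraic part of the problem was settled by Hovey and Sadofsky
\cite{HovSad}. The degree in which an invertible spectrum has its rational
homology defines a splitting
\begin{equation}\label{split}
\Pic(\cL_n)\cong \ZZ\times\kappa(\cL_n),
\end{equation}
and every $Y\in\kappa(\cL_n)$ has $E(n)_\ast Y\cong E(n)_\ast S^0$ as a
comodule. The non-trivial elements of $\kappa(\cL_n)$ are called {\it exotic}.
Hovey and Sadofsky also showed that there are none if $2p-2>n^2+n$. This leaves
the question of whether they exist when $n$ is large compared to $p$.

To our knowledge the literature contains exotic elements in only two cases.
For $p=2$ we have $\kappa(\cL_1)\cong\ZZ/2$ by \cite{HovSad}. For $p=3$, Kamiya
and Shimomura \cite{KS} showed that $\kappa(\cL_2)\ne 0$, and Goerss, Henn,
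Mahowald and Rezk \cite{GHMR} found that this group is $\ZZ/3\times\ZZ/3$. We
answer the question at the prime $2$ for all $n$. Let $E_n$ be the Lubin-Tate
spectrum, with $C_2$ acting through the formal inverse.

\begin{thm}\label{main}
Let $p=2$ and $n\geq 1$. There is an exotic element $Y_n\in\kappa(\cL_n)$ with
the following properties:
\begin{enumerate}
\item $L_{n-1}Y_n\simeq L_{n-1}S^0$;
\item $E_n^{hC_2}\wedge Y_n\simeq\Sigma^{2^{n+1}}E_n^{hC_2}$ as
$E_n^{hC_2}$-modules;
\item the order of $Y_n$ is a power of $2$ dividing $3^n-1$.
\end{enumerate}
\end{thm}

The period of $E_n^{hC_2}$ is exactly $2^{n+2}$, and the module in (2) depends
only on $L_{K(n)}Y_n$. Hence we have the following consequence.

\begin{cor}
Let $p=2$ and $n\geq 1$. Then $\Pic(\cL_n)$ is not generated by $L_nS^1$, the
map $\Pic(\cL_n)\to\Pic(\cL_{n-1})$ is not injective, and the map
$\kappa(\cL_n)\to\Pic(\cK_n)$ is not zero.
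\end{cor}

More was known in the $K(n)$-local category. There Heard, Li and Shi
\cite{HLS}, using \cite{BGHS}, produced exotic elements for $p=2$ and every
$n$, and the exotic group for $n=p=2$ is computed in \cite{BBGHPS}. However, an
invertible $K(n)$-local spectrum $X$ comes from $\Pic(\cL_n)$ only if the
$L_{n-1}L_{K(n)}S^0$-module $L_{n-1}X$ is extended from $L_{n-1}S^0$. In
\cite{GHMR} this is checked using explicit calculations at $n=2$, and these
have no counterpart for general $n$. We glue along the fracture square, as in
\cite{GHMR}, but we arrange that $L_{n-1}X$ is trivial from the outset.

There are three steps. In Section 3 we use the higher roots of unity of
\cite{HL,Wes,CSY} to turn cohomology classes of the Morava stabilizer group,
of degree $n+1$, into invertible spectra. These are trivial at level $n-1$
because $K(\ZZ/2^s,n)$ is $E(n-1)$-acyclic. In Section 4 we find such a class
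with non-zero restriction to $C_2$. This is easy if $n$ is odd. In general it
comes from the Euler class of a punctured Banach-Colmez space, which was
recognized as a homology sphere in \cite{Coheight}. In Section 5 we show that
the resulting spectrum is non-trivial, using the duality theorem of \cite{HLS}.
We do not determine the whole group $\kappa(\cL_n)$, and we make no claim about
odd primes.

\section{Background}

From now on $p=2$ and $n\geq 1$. Ring spectra are $E_\infty$, and group actions
on spectra are meant in the Borel sense. The cohomology of a topological group
is continuous cohomology.

\subsection{The stabilizer group and Galois descent}

Let $\Gamma$ be the Honda formal group of height $n$ over $\FF_2$. Its
endomorphisms over $\Fb$ form the maximal order in a division algebra $D$ over
$\QQ_2$, and the Frobenius endomorphism $\Pi$ satisfies $\Pi^n=2$. Let $\St$ be
the group of units of this order and put
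$$
\GG=\St\rtimes\Gal(\Fb/\FF_2).
$$
Sending $\Pi$ to the Frobenius of $\Fb$ embeds
$D^\times=\St\rtimes\Pi^{\ZZ}$ densely in $\GG$. The subgroup $\ZZ_2^\times$ is
central in $\GG$ and contains $C_2=\{\pm 1\}$. Let $\Nrd$ be the reduced norm,
normalize the absolute value by $|2|=1/2$, and define
$$
\chi:D^\times\longrightarrow\ZZ_2^\times,\qquad
\chi(g)=\big(\Nrd(g)\,|\Nrd(g)|\big)^{-1}.
$$
Since $\chi(\Pi)=(-1)^{n-1}$, this character extends to $\GG$.

We write $E=E_n$ and $\Eb$ for the Lubin-Tate spectra of $\Gamma$ over
$\FF_{2^n}$ and $\Fb$. The group $\GG$ acts on $\Eb$ from the left, by
transport of structure.

\begin{rem}\label{wedge}
The roots of unity of odd order generate an \'etale extension of the sphere on
which $\St$ acts trivially, so they lift to $\pi_0\Eb^{hC_2}$. A basis of $\Fb$
over $\FF_{2^n}$ therefore gives a $C_2$-equivariant equivalence of $E$-modules
$L_{K(n)}\bigvee E\simeq\Eb$.
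\end{rem}

Let $M_nX$ be the fiber of $L_nX\to L_{n-1}X$. We recall from
\cite[Theorem 6.19]{HovStr} that $L_nX$ is the pull-back of $L_{n-1}X$ and
$L_{K(n)}X$ over $L_{n-1}L_{K(n)}X$, so that $M_nX\simeq M_nL_{K(n)}X$. We also
recall that
$$
\pi_\ast M_n\Eb\cong
\Sigma^{-n}\Eb_\ast/(2^\infty,u_1^\infty,\ldots,u_{n-1}^\infty).
$$
In particular these groups are torsion and $\pi_{n+1}M_n\Eb=0$.

Let $U\subseteq\GG$ be an open normal subgroup, and put $Q=\GG/U$ and
$R=\Eb^{hU}$. Then $R$ is a faithful $Q$-Galois extension of $L_{K(n)}S^0$, and
$P\mapsto P^{hQ}$ is a symmetric monoidal equivalence from $K(n)$-local
$Q$-equivariant $R$-modules to $\cK_n$. See \cite{DH}, \cite{Rog} and
\cite[\S 10]{Mat}.

\begin{lem}\label{commute}
For any such module $P$, the map $P^{hQ}\to(L_{n-1}P)^{hQ}$ is the
$E(n-1)$-localization.
\end{lem}

\begin{proof}
The target is $E(n-1)$-local, so there is a natural map
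$L_{n-1}(P^{hQ})\to(L_{n-1}P)^{hQ}$. The $Q$-spectra for which it is an
equivalence form a thick subcategory containing the induced $Q$-spectra.

By the Hopkins-Ravenel theorem, in the form given in \cite[\S 10]{Mat}, the
thick ideal of $\cK_n$ generated by $E$ is everything. Since $E$ is a retract
of the $R$-module $\Eb$, the same holds for $R$. Hence $P$ lies in the thick
subcategory generated by the spectra $L_{K(n)}(R\wedge R\wedge X)$, with $Q$
acting on the first factor. These are induced because $R$ is Galois.
\end{proof}

\subsection{The action of $C_2$}

Let $\sigma$ be the sign representation of $C_2$, and write $IX$ for the
Brown-Comenetz dual of $X$. We will use the following two results. The first is
part of the calculation of the fixed point spectral sequence by Hahn and Shi.

\begin{thm}[\cite{HahnShi}]\label{hahn-shi}
There is a $C_2$-equivariant equivalence $E\wedge S^{1+\sigma}\simeq E$. The
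map $\pi_0E^{hC_2}\to\pi_0E$ is onto, and the Tate spectrum $E^{tC_2}$ is
contractible.
\end{thm}

\begin{thm}[\cite{HLS}]\label{hls}
1.) The Picard group of $E^{hC_2}$-modules is cyclic of order $2^{n+2}$,
generated by $\Sigma E^{hC_2}$.

2.) There is a $C_2$-equivariant equivalence $IM_nE\simeq\Sigma^{n+4}E$.
\end{thm}

\subsection{Higher roots of unity}

For a ring spectrum $R$, maps of spectra $\Sigma^jH\ZZ/2^s\to gl_1R$ are the
same as ring maps $\Sigma^\infty_+K(\ZZ/2^s,j)\to R$. The space
$K(\ZZ/2^s,j)$ is $K(i)$-acyclic for $i<j$; see \cite{RW}, and \cite{JW,HL}
for the prime $2$. It follows that
\begin{equation}\label{acyclic}
[\Sigma^jH\ZZ/2^s,gl_1R]=0\qquad\text{if $R$ is $E(i)$-local and $j>i$.}
\end{equation}
Following \cite{CSY}, we call
$$
\mu_s(R)=[\Sigma^nH\ZZ/2^s,gl_1R]
$$
the group of $2^s$-th {\it roots of unity of height $n$}. The next result is
the known calculation of the cyclotomic character \cite{Wes,CSY}. We go through
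it because we will have to distinguish $\chi$ from $\chi^{-1}$.

\begin{prop}\label{roots}
There is an isomorphism of $\GG$-modules $\mu_s(\Eb)\cong\ZZ/2^s(\chi)$. For an
open normal subgroup $U$ we have $\mu_s(\Eb^{hU})=\mu_s(\Eb)^U$.
\end{prop}

\begin{proof}
Hopkins and Lurie \cite[\S\S 3.4--3.5]{HL} identify the spectrum of the
completed $\Eb$-homology of $K(\ZZ/2^s,n)$ with the scheme of alternating
$n$-linear forms, with values in the multiplicative group, on the
$2^s$-torsion of the universal deformation of $\Gamma$. These schemes are
\'etale of order $2^s$, and they form a $2$-divisible group which is Cartier
dual to the $n$-th exterior power of the deformation.

Thus $\mu_s(\Eb)=T/2^s$, where $T\cong\ZZ_2$ is the Tate module of alternating
forms on $\Gamma$ over $\Fb$. Precomposition with an endomorphism $g$ multiplies
a form by the determinant of $g$ on the Dieudonn\'e module, which is $\Nrd(g)$.
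An element $g\in\St$ acts by precomposition with $g^{-1}$, hence by $\chi(g)$.
The Frobenius twist $f^{(2)}$ of a form $f$ satisfies
$$
f^{(2)}(\Pi x_1,\ldots,\Pi x_n)=f(x_1,\ldots,x_n)^2.
$$
In $T$ this reads $\Nrd(\Pi)f^{(2)}=2f$, so $f^{(2)}=\chi(\Pi)f$.

By \cite{CSY}, $L_{K(n)}\Sigma^\infty_+K(\ZZ/2^s,n)$ is a finite product of
Galois extensions of $L_{K(n)}S^0$. The second statement now follows from the
Galois correspondence.
\end{proof}

\section{Exotic elements from roots of unity}

In this section we construct elements of $\kappa(\cL_n)$ from cohomology
classes. We then state the two results from which Theorem \ref{main} will
follow.

For a ring spectrum $R$, define $\Phi(R)$ by the cofiber sequence
\begin{equation}\label{phi}
gl_1R\longrightarrow gl_1L_{n-1}R\longrightarrow\Phi(R)
\longrightarrow\Sigma gl_1R.
\end{equation}
The space $\Omega^\infty\Phi(R)$ is the fiber of $BGL_1R\to BGL_1L_{n-1}R$. So
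it classifies pairs $(P,t)$, where $P$ is an $R$-module equivalent to $R$ and
$t:L_{n-1}R\to L_{n-1}P$ is an equivalence of modules. The sum is given by the
smash product over $R$.

\begin{const}\label{glue}
Let $R=\Eb^{hU}$ and $Q=\GG/U$ as above. An element of $\pi_0\Phi(R)^{hQ}$ is a
pair $(P,t)$ in which both $P$ and $t$ are $Q$-equivariant. As in
\cite[\S 6]{GHMR}, we define an $E(n)$-local spectrum by a pull-back square
$$
\xymatrix{
Y(P,t)\ar[r]\ar[d] & P^{hQ}\ar[d]\\
L_{n-1}S^0\ar[r] & (L_{n-1}P)^{hQ}.
}
$$
The bottom map is the unit of $(L_{n-1}R)^{hQ}$ followed by $t^{hQ}$.
\end{const}

\begin{prop}\label{glue-hom}
This construction defines a homomorphism
$\pi_0\Phi(R)^{hQ}\to\kappa(\cL_n)$. We have
$L_{n-1}Y(P,t)\simeq L_{n-1}S^0$, and there is a $C_2$-equivariant equivalence
of $\Eb$-modules
$$
\Eb\wedge Y(P,t)\simeq\Eb\wedge_RP.
$$
\end{prop}

\begin{proof}
The bottom row of the square is $K(n)$-acyclic, so the top map is the
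$K(n)$-localization. By Lemma \ref{commute} the left map is the
$E(n-1)$-localization. The same lemma and the fracture square give
$Y(R,1)\simeq L_nS^0$.

The corners of the square are lax monoidal functors of $(P,t)$, so there is a
map of $E(n)$-local spectra
$$
Y(P,t)\wedge Y(P',t')\longrightarrow Y(P\wedge_RP',t\wedge t').
$$
It is a $K(n)$-equivalence by Galois descent. After applying $L_{n-1}$ it is the
multiplication of $L_{n-1}S^0$, which is also an equivalence. So the map is an
equivalence, and we have a homomorphism to $\Pic(\cL_n)$. The rational homology
of $Y(P,t)$ is that of $L_{n-1}S^0$, so the image lies in $\kappa(\cL_n)$.

Finally, the map $Y(P,t)\to P^{hQ}$ induces an equivariant module map
$\Eb\wedge Y(P,t)\to\Eb\wedge_RP$. This is a $K(n)$-equivalence by descent. Both
sides are $K(n)$-local, since $Y(P,t)$ is dualizable in $\cL_n$ and $P$ is free.
\end{proof}

\begin{const}\label{theta}
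Let $R$ be a $K(n)$-local ring spectrum. Apply $F(H\ZZ/2^s,-)$ to (\ref{phi}),
and use (\ref{acyclic}) for $R$ and for $L_{n-1}R$. We find that
$F(H\ZZ/2^s,\Phi(R))$ has no homotopy above degree $n+1$, and that its homotopy
group in degree $n+1$ is $\mu_s(R)$. Taking the $n$-connected cover and
restricting along the unit $S^0\to H\ZZ/2^s$, we obtain a natural transformation
$$
\theta:\Sigma^{n+1}H\mu_s(R)\longrightarrow F(H\ZZ/2^s,\Phi(R))
\longrightarrow\Phi(R).
$$
Now take $R=\Eb^{hU}$, where $U$ acts trivially on $\ZZ/2^s(\chi)$. Passing to
homotopy fixed points and using Propositions \ref{roots} and \ref{glue-hom},
we get a homomorphism
$$
H^{n+1}(Q,\ZZ/2^s(\chi))\xrightarrow{\ \theta\ }\pi_0\Phi(R)^{hQ}
\longrightarrow\kappa(\cL_n),
$$
which we write as $c\mapsto Y(c)$.
\end{const}

{\bf For the rest of the paper $2^s$ is the largest power of $2$ dividing
$3^n-1$.}

If $n$ is odd then $s=1$, and if $n$ is even then $\chi(-1)=1$. In either case
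$C_2$ acts trivially on $\ZZ/2^s(\chi)$ and
\begin{equation}\label{c2-coh}
H^{n+1}(C_2,\ZZ/2^s(\chi))\cong\ZZ/2.
\end{equation}
The non-zero class is represented by the cellular cochain which sends the
$(n+1)$-cell of $\mathbb{R}P^\infty$ to the element of order $2$.

The following two theorems are proved in Sections 4 and 5 respectively.

\begin{thm}\label{exist}
There is a class in $H^{n+1}(\GG,\ZZ/2^s(\chi))$ whose restriction to $C_2$ is
non-zero.
\end{thm}

\begin{thm}\label{detect}
Suppose that $c\in H^{n+1}(Q,\ZZ/2^s(\chi))$ has non-zero restriction along
$C_2\to Q$. Then $\Eb\wedge Y(c)$ and $\Eb$ are not equivalent as
$C_2$-equivariant $\Eb$-modules.
\end{thm}

\begin{exam}
Let $n$ be odd. The reduction of $\chi$ modulo $4$ is a homomorphism
$\epsilon:\GG\to\ZZ/2$ with $\epsilon(-1)\neq 0$, and the class
$\epsilon^{n+1}$ proves Theorem \ref{exist}. For $n=1$ the spectrum
$Y(\epsilon^2)$ must be the exotic element of \cite{HovSad}, and part (2) of
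Theorem \ref{main} is the familiar equivalence
$KO\wedge Y_1\simeq\Sigma^4KO$ after $2$-completion. If $n$ is even then $-1$
is a square in $\St$, and no such $\epsilon$ exists.
\end{exam}

\section{An Euler class for the stabilizer group}

To prove Theorem \ref{exist} we let $D^\times$ act on a cohomology
$(n+1)$-sphere on which $C_2$ acts freely. The sphere is the one studied by
Barthel, Mann, Ray, Schlank, Senger, Weinstein and Zhou \cite{Coheight}, who
compute its coherent cohomology in characteristic $p$ from the presentation
(\ref{present}) below. We need coefficients in $\ZZ/2^r$ and the exact
orientation character, so we give a direct calculation.

\subsection{A cohomology sphere}

Let $C$ be the completion of an algebraic closure of $\QQ_2$, with a fixed
compatible system of $2$-power roots of unity. We work with v-stacks over $C$
and with coefficients in $\Lambda=\ZZ/2^r$. For a v-sheaf $X$, consider the
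condition
\begin{equation}\label{family}
H^j(X\times T,\Lambda)=\map(T,H^j(X,\Lambda))
\quad\text{for all $j$ and all profinite sets $T$,}
\end{equation}
where $\map$ denotes locally constant functions. The cohomology of an affinoid
rigid space is its \'etale cohomology, and it satisfies (\ref{family}); see
\cite[\S\S 14--15]{Sch}. If a locally profinite group $H$ acts on $X$ and
(\ref{family}) holds, then the \v{C}ech nerve of $X\to[X/H]$ gives a spectral
sequence
\begin{equation}\label{descent}
H^i(H,H^j(X,\Lambda))\Longrightarrow H^{i+j}([X/H],\Lambda).
\end{equation}
The same applies if $\Lambda$ is twisted by a character of $H$.

Covariant Dieudonn\'e theory attaches to $\Gamma$ a vector bundle
$\cE\cong\cO(1/n)$ on the Fargues-Fontaine curve, with a left action of $D$. Let
$D^\times$ act on the dual $\cE^\vee$ by the inverse transpose. Let $N$ be the
Banach-Colmez space over $C$ whose value on a perfectoid space is $H^1$ of
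$\cE^\vee$ on the associated curve \cite[\S II.2]{FS}. We put
$$
Z=N\setminus\{0\}.
$$

Let $L\subseteq D$ be any maximal subfield, and embed $L$ in $C$. The action of
$L$ makes $\cE^\vee$ the direct image of a line bundle of degree $-1$ on the
curve for $L$. This line bundle is isomorphic to the ideal sheaf $\cO(-1)$ of the
point defined by $C$. The cohomology sequence of $\cO(-1)\subseteq\cO$ gives an
$L$-linear isomorphism $N\cong\mathbb{A}^1_C/L$; see the proof of
\cite[Proposition II.2.5]{FS}. Hence
\begin{equation}\label{present}
Z\cong\Omega/L,\qquad\Omega=\mathbb{A}^1_C\setminus L.
\end{equation}
Here $L$ acts by translations, and $g\in L^\times\subseteq D^\times$ acts by
multiplication by $g^{-1}$.

\begin{prop}\label{sphere}
The sheaf $Z$ satisfies (\ref{family}), and there are isomorphisms of
$D^\times$-modules, compatible as $r$ varies,
$$
H^j(Z,\Lambda)\cong
\begin{cases}
\Lambda & j=0,\\
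\Lambda(\chi^{-1}) & j=n+1,\\
0 & \text{otherwise.}
\end{cases}
$$
\end{prop}

\begin{proof}
For $m\geq 1$ let $\Omega_m\subseteq\Omega$ be the affinoid defined by
$|z|\leq|2|^{-m}$ and $|z-v|\geq|2|^m$ for all $v\in L$. Put
$$
A_m=\{v\in L: |v|\leq|2|^{-m}\},\qquad B_m=\{v\in L:|v|<|2|^m\}.
$$
Both groups are isomorphic to $\ZZ_2^n$. The affinoid $\Omega_m$ is a closed disc
with one open disc removed for each element of $A_m/B_m$, and $Z$ is the
increasing union of the open subsheaves $Z_m=\Omega_m/A_m$.

We use the standard facts about a disc with holes; see \cite[Chapter 2]{FvdP} and
\cite[\S 6]{Ber}. It is connected, its cohomology vanishes above degree $1$, and
$H^1(\Omega_m,\Lambda)=\cO(\Omega_m)^\times/2^r$. Every unit has the form
$$
a(1+h)\prod_{v\in A_m/B_m}(z-v)^{k_v},\qquad a\in C^\times,\quad\|h\|<1,
$$
and the integers $k_v$ are unique. They define $A_m$-equivariant surjections
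\begin{equation}\label{residue}
H^1(\Omega_m,\Lambda)\longrightarrow\Lambda[A_m/B_m].
\end{equation}
These are compatible with restriction. The transition map on the right kills the
cosets outside $A_m$ and pushes forward the others.

The kernels of (\ref{residue}) form a pro-zero tower. Indeed, let $h$ be a
function on $\Omega_{m+j}$ with $\|h\|<1$. Its Mittag-Leffler decomposition shows
that $|h(z)-h(z')|\leq|2|^j$ for $z,z'\in\Omega_m$. So if $j\geq r+2$, the
restriction of $1+h$ to $\Omega_m$ is a $2^r$-th power.

Now consider the tower of spectral sequences (\ref{descent}) for the action of
$A_m$ on $\Omega_m$. Since $A_m=2A_{m+1}$, the tower $\{H^i(A_m,\Lambda)\}$ is
pro-zero for $i>0$. By the last paragraph and Shapiro's lemma, the tower
$\{H^i(A_m,H^1(\Omega_m,\Lambda))\}$ is pro-isomorphic to
$\{H^i(B_m,\Lambda)\}$, with corestrictions as transition maps. We have
$B_{m+1}=2B_m$. If we identify the two groups by scaling, then corestriction is
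multiplication by $2^{n-i}$ in degree $i\leq n$. So this tower is constant for
$i=n$ and pro-zero otherwise.

It follows that $\{H^j(Z_m,\Lambda)\}$ is pro-isomorphic to $\Lambda$ for $j=0$
and $j=n+1$, and is pro-zero for all other $j$. The spectral sequences for
$\Omega_m\times T$ show that each $Z_m$ satisfies (\ref{family}). The Milnor
sequence now gives (\ref{family}) for $Z$, together with the stated groups.

It remains to find the action on the top group. We have shown that
$$
H^{n+1}(Z,\Lambda)\cong\lim_B H^n(B,\Lambda),
$$
where the limit is taken along corestrictions over the lattices $B\subseteq L$.
The calculation applies equally to rescalings of the $\Omega_m$, so this
isomorphism is natural for multiplication by $g\in L^\times$. Suppose that
$gB\subseteq B$, and use coefficients in $\ZZ_2$. Restriction
$H^n(B)\to H^n(gB)$ followed by pull-back along $g:B\to gB$ is multiplication by
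the norm of $g$, which is $\Nrd(g)$. Restriction followed by corestriction is
multiplication by the index $|\Nrd(g)|^{-1}$. Hence pull-back along
multiplication by $g$ is $\chi(g)^{-1}$ on the limit.

Since $g$ acts on $Z$ as multiplication by $g^{-1}$, this pull-back is the left
action of $g$ on cohomology. The elements just considered generate $L^\times$,
and every element of $D^\times$ lies in some maximal subfield $L$. The result
follows.
\end{proof}

\subsection{The Euler class}

\begin{const}
Consider the spectral sequence (\ref{descent}) for $[Z/D^\times]$ with
coefficients in $\Lambda(\chi)$. By Proposition \ref{sphere} it has two rows, and
$E_2^{0,n+1}=\Lambda$. We set
$$
e_r=d_{n+2}(1)\in H^{n+2}(D^\times,\ZZ/2^r(\chi)).
$$
The group $\St$ is compact and $2$-adic analytic, so it has finite cohomology
groups with finite coefficients. The groups $\ZZ$ and $\widehat{\ZZ}$ have the
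same cohomology with finite coefficients. Hence
$H^j(\GG,\ZZ/2^r(\chi))$ is finite and maps isomorphically to
$H^j(D^\times,\ZZ/2^r(\chi))$. The classes $e_r$ are compatible, so they define
the {\it Euler class}
$$
e\in H^{n+2}(\GG,\ZZ_2(\chi)).
$$
\end{const}

\begin{prop}\label{restrict}
The restriction of $e$ to $C_2$ is non-zero.
\end{prop}

\begin{proof}
We use coefficients in $\FF_2$. If $e_1$ restricts to zero, then the spectral
sequence for $[Z/C_2]$ collapses, since it is a spectral sequence of
$H^\ast(C_2)$-modules. Then $[Z/C_2]$ has cohomology in every degree $j\geq 0$.
By the Milnor sequence, it is therefore enough to show that the cohomology of
$$
[Z_m/C_2]=[\Omega_m/(A_m\rtimes C_2)]
$$
vanishes above degree $n+2$ for all $m$.

Choose a basis of $A_m$, and let $H=\ZZ^n\rtimes C_2$ be the resulting dense
subgroup of $A_m\rtimes C_2$, with the discrete topology. The two groups have
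the same cohomology with coefficients in any discrete $2$-torsion
$(A_m\rtimes C_2)$-module. So by (\ref{descent}) we may replace our stack by
$[\Omega_m/H]$.

The group $H$ acts on $\mathbb{R}^n$, which is a contractible $H$-CW complex of
dimension $n$. Each stabilizer $H'$ is trivial or is generated by a map
$z\mapsto v-z$. The fixed point $v/2$ of this map lies in $L$, so $H'$ acts freely
on $\Omega_m$. Thus $[\Omega_m/H']$ is an affinoid curve, and has no cohomology
above degree $2$. The spectral sequence of the cell filtration of $\mathbb{R}^n$
gives the bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
The central element $3\in\GG$ acts trivially on cohomology and acts by $3^{-n}$
on $\ZZ_2(\chi)$. Hence $2^se=0$. So $e$ is the Bockstein of a class
$c\in H^{n+1}(\GG,\ZZ/2^s(\chi))$ for the sequence
$$
0\longrightarrow\ZZ_2(\chi)\xrightarrow{\ 2^s\ }\ZZ_2(\chi)
\longrightarrow\ZZ/2^s(\chi)\longrightarrow 0.
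$$
By Proposition \ref{restrict}, the restriction of $c$ to $C_2$ is non-zero.
\end{proof}

\section{Detection by $E^{hC_2}$}

Here is the plan for the proof of Theorem \ref{detect}. A trivialization of
$\Eb\wedge Y(c)$ would give an invariant unit of $L_{n-1}\Eb$, together with a
lift to $\Eb$ over the $n$-skeleton of $EC_2$ which does not extend over the next
cell. We then forget that this element is a unit, and use duality to show that no
invariant element of $L_{n-1}\Eb$ can behave in this way. Passing between units
and the underlying additive spectrum is a technique of Mathew and Stojanoska
\cite{MS}.

We write $\Phi=\Phi(\Eb)$, $M=M_n\Eb$ and $W=(n+2)\sigma$.

\subsection{Two injectivity results}

\begin{lem}\label{theta-inj}
The map $\theta:\mu_s(\Eb)\to\pi_{n+1}\Phi$ is injective.
\end{lem}

\begin{proof}
We use the following theorem of Ando, Hopkins and Rezk
\cite[Theorem 4.11]{AHR}; see also \cite{BCSY}. If $R$ is an $E(n)$-local ring
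spectrum, then the fiber of $gl_1R\to L_ngl_1R$ has no homotopy above degree $n$.

Applying this to $\Eb$ and $L_{n-1}\Eb$, we see that the fiber $d$ of
$\Phi\to L_n\Phi$ has no homotopy above degree $n+1$. Since $H\ZZ/2^s$ is
$E(n)$-acyclic,
$$
\mu_s(\Eb)\cong[\Sigma^{n+1}H\ZZ/2^s,\Phi]\cong[\Sigma^{n+1}H\ZZ/2^s,d]
\cong\Hom(\ZZ/2^s,\pi_{n+1}d).
$$
The map $\theta$ is the inclusion of this group in $\pi_{n+1}d$, followed by
$\pi_{n+1}d\to\pi_{n+1}\Phi$. So it suffices to show that $\pi_{n+2}L_n\Phi=0$.

Let $\Phi'$ be the $1$-connected cover of $\Phi$. The $E(n)$-localization of an
Eilenberg-MacLane spectrum is its rationalization, so
$\pi_{n+2}L_n\Phi\cong\pi_{n+2}L_n\Phi'$. The space
$\Omega^\infty\Sigma^{-1}\Phi'$ is the base point component of the fiber of
$GL_1\Eb\to GL_1L_{n-1}\Eb$. Subtracting $1$ identifies it with the base point
component of $\Omega^\infty M$. In particular $\Phi'$ is rationally trivial.

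By the theorem of Bousfield and Kuhn \cite{Kuhn}, for $i\geq 1$ the
$K(i)$-localization of a spectrum depends only on its underlying pointed space.
Thus $L_{K(i)}\Phi'$ is trivial for $i<n$ and is $\Sigma\Eb$ for $i=n$. We
conclude that $L_n\Phi'\simeq M_n\Phi'\simeq\Sigma M$. Since $\pi_{n+1}M=0$, we
are done.
\end{proof}

\begin{lem}\label{transfer}
The transfer
$\pi_0(M\wedge S^{2-W})\to\pi_0(M\wedge S^{2-W})^{hC_2}$ is injective.
\end{lem}

\begin{proof}
The transfer is the map to the homotopy orbits followed by the norm map. The norm
map is an equivalence, because its cofiber is a module over $E^{tC_2}\simeq\ast$.
By Remark \ref{wedge}, $M$ is equivariantly a wedge of copies of $M_nE$. So it is
enough to show that $\pi_0X\to\pi_0X_{hC_2}$ is injective for
$X=M_nE\wedge S^{2-W}$.

The Pontryagin dual of this map is $\pi_0(IX)^{hC_2}\to\pi_0IX$. Theorems
\ref{hls} and \ref{hahn-shi} give equivariant equivalences
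$$
IX\simeq\Sigma^{n+4}E\wedge S^{W-2}\simeq E\wedge S^{(n+2)(1+\sigma)}\simeq E.
$$
So the dual map is $\pi_0E^{hC_2}\to\pi_0E$, which is onto.
\end{proof}

The unit sphere $S(W)$ is the $(n+1)$-skeleton of $EC_2$, and its equator is the
$n$-skeleton. Collapsing the equator gives a map
$q:S(W)_+\to C_{2+}\wedge S^{n+1}$. For any $C_2$-spectrum $X$ we get a
homomorphism
$$
q^\ast:\pi_{n+1}X\longrightarrow[S(W)_+,X]^{C_2}.
$$

\begin{cor}\label{no-extension}
Let $x\in\pi_{n+1}\Sigma M$. If $q^\ast x$ is the restriction of an element of
$\pi_0(\Sigma M)^{hC_2}$, then $x=0$.
\end{cor}

\begin{proof}
There is a cofiber sequence of $C_2$-spectra
$$
S^{W-1}\xrightarrow{\ \delta\ }S(W)_+\longrightarrow S^0,
$$
and the hypothesis says that $\delta^\ast q^\ast x=0$. Equivariant maps
$S^{W-1}\to C_{2+}\wedge S^{n+1}$ are classified by their degree onto one wedge
summand, and the transfer is the map of degree $1$. The map $q\delta$ has degree
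$\pm1$. So the transfer of $x$ vanishes in
$[S^{W-1},\Sigma M]^{C_2}=\pi_0(M\wedge S^{2-W})^{hC_2}$, and Lemma
\ref{transfer} applies.
\end{proof}

\subsection{The proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{detect}]
Let $\xi\in\pi_0\Phi^{hC_2}$ be the image of $\theta(c)$. Let
$\iota\in\pi_{n+1}\Phi$ be the image under $\theta$ of the element of order $2$ in
$\mu_s(\Eb)$. Then $\iota\neq0$ by Lemma \ref{theta-inj}. By the naturality of
$\theta$ and the description of the generator of (\ref{c2-coh}), the restriction
of $\xi$ to $S(W)$ is $q^\ast\iota$.

By Proposition \ref{glue-hom}, the image of $\xi$ in
$\pi_0(\Sigma gl_1\Eb)^{hC_2}$ classifies the equivariant module $\Eb\wedge Y(c)$.
Suppose that this module is trivial. Then by (\ref{phi}) the class $\xi$ comes
from an equivariant map
$$
w:EC_2\longrightarrow GL_1L_{n-1}\Eb.
$$
We compare the two equivariant fiber sequences
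$$
\xymatrix@R=14pt{
GL_1\Eb\ar[r]\ar[d] & GL_1L_{n-1}\Eb\ar[r]\ar[d] & \Omega^\infty\Phi\\
\Omega^\infty\Eb\ar[r] & \Omega^\infty L_{n-1}\Eb\ar[r]^-{\partial} &
\Omega^\infty\Sigma M.
}
$$
The vertical maps are inclusions of unions of components.

Choose an equivariant homotopy from $\xi|_{S(W)}$ to $q^\ast\iota$. On the equator
$S^n$ this is a null-homotopy, so it defines an equivariant lift
$\tilde w:S^n\to GL_1\Eb$ of $w$. Let $v$ be the value of $\tilde w$ at a base
point. The restriction of $w$ to the upper hemisphere, together with $\tilde w$,
defines a relative homotopy class
$$
y\in\pi_{n+1}(GL_1L_{n-1}\Eb,GL_1\Eb,v)
=\pi_{n+1}(\Omega^\infty L_{n-1}\Eb,\Omega^\infty\Eb,v).
$$
The top fiber sequence identifies this group with $\pi_{n+1}\Phi$ and takes $y$ to
$\iota$. Hence $y\neq0$. The bottom fiber sequence identifies the same group with
$\pi_{n+1}\Sigma M$, and so takes $y$ to an element $x\neq0$.

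The lift $\tilde w$ also gives an equivariant null-homotopy of $\partial w$ on the
equator. The resulting class on the upper hemisphere is $x$, so
$\partial w|_{S(W)}=q^\ast x$. But $\partial w$ is defined on all of $EC_2$. This
contradicts Corollary \ref{no-extension}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The class of Theorem \ref{exist} is inflated from a class
$c\in H^{n+1}(Q,\ZZ/2^s(\chi))$ for some finite quotient $Q$ of $\GG$. Put
$Y_n=Y(c)$. Part (1) follows from Proposition \ref{glue-hom}, and part (3) holds
because $2^sc=0$. By Theorem \ref{detect}, the invertible $E^{hC_2}$-module
$E^{hC_2}\wedge Y_n$ is non-trivial. In particular $Y_n$ is exotic.

By Theorem \ref{hls}, the only element of order $2$ in the Picard group of
$E^{hC_2}$ is $\Sigma^{2^{n+1}}E^{hC_2}$. So for part (2) it remains to show that
$E^{hC_2}\wedge Y(2c)$ is trivial. By (\ref{c2-coh}) the class $2c$ restricts to
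zero on $C_2$. By Proposition \ref{glue-hom}, the module $\pi_0(\Eb\wedge Y(2c))$
therefore has a generator which lifts to the homotopy fixed points. Under the
decomposition of Remark \ref{wedge}, some component of this element generates
$\pi_0(E\wedge Y(2c))$. That component defines an equivariant equivalence of
modules $E\simeq E\wedge Y(2c)$. Since $Y(2c)$ is dualizable, taking homotopy
fixed points gives $E^{hC_2}\simeq E^{hC_2}\wedge Y(2c)$.
\end{proof}

\end{document}
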